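# Riesz transforms characterize $H^1$ and BMO on all two-sided chord-arc boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** D. Mitrea, I. Mitrea and M. Mitrea proved that the Riesz transforms characterize $H^1$ and BMO on boundaries of Ahlfors regular domains whose unit normal has vanishing or small mean oscillation. We remove the smallness hypothesis. Both characterizations hold on the boundary of every two-sided chord-arc domain, in particular of every Lipschitz domain, in every dimension. We deduce this from an F. and M. Riesz theorem for two-sided NTA domains that requires no rectifiability. We also find a necessary condition on harmonic measure for the $H^1$ characterization on a compact uniformly rectifiable set, and prove that it is sufficient in the plane.

## 1. Introduction

Let $d\ge2$ and $n=d-1$. Let $E$ be the fundamental solution of $\Delta$ in $\mathbb R^d$, and $K=\nabla E=c_d\,x/|x|^d$. For a closed set $\Sigma$ put $\delta(X)=\operatorname{dist}(X,\Sigma)$ and $\sigma=\mathcal H^n|_\Sigma$. If $\Sigma$ is uniformly rectifiable (UR) of dimension $n$, the Riesz transforms
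$$R_jf(x)=\mathrm{p.v.}\int K_j(x-y)f(y)\,d\sigma(y)$$
exist a.e., are bounded on $L^2(\sigma)$, and are of weak type $(1,1)$. We study the identities
$$H^1(\sigma)=\{f\in L^1(\sigma):R_jf\in L^1(\sigma),\ 1\le j\le d\},\tag{1.1}$$
$$\mathrm{BMO}(\sigma)=L^\infty(\sigma)+\sum_{j=1}^dR_jL^\infty(\sigma).\tag{1.2}$$
Here $H^1$ is the atomic Hardy space of Coifman and Weiss. On unbounded sets, $R_j$ is defined on $L^\infty$ modulo constants in the usual way.

### Known results

On a hyperplane these identities are classical [FS]. Fabes and Kenig [FK] proved (1.1) on compact $C^1$ boundaries. The best result we know that holds in all dimensions is that of Mitrea, Mitrea and Mitrea [MMM, Theorems 1.4–1.6]. They prove (1.1) and (1.2) on the boundary of an Ahlfors regular domain with unit normal $\nu$ in two cases:

- the boundary is compact and $\nu$ is in VMO, or sufficiently close to it;
- the boundary is unbounded and $\|\nu\|_{\mathrm{BMO}}$ is sufficiently small.

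In the plane, conformal mapping gives a Hardy space theory for Lipschitz and chord-arc curves [Ke, JK2]. Subsets of a line are studied in [Zi].

The method of [FK, MMM] uses the subharmonicity of $|F|^\theta$, $\theta\ge\frac{d-2}{d-1}$, for monogenic $F$. It requires solvability of the $L^p$ Dirichlet problem for some $p\le\frac{d-1}{d-2}$. This is unavailable for general Lipschitz domains when $d\ge4$, and for general chord-arc domains when $d\ge3$.

### New results

For an open set $\Omega$ write $\Omega_+=\Omega$, $\Omega_-=\mathbb R^d\setminus\overline\Omega$ and $\Sigma=\partial\Omega\ne\emptyset$. We call $\Omega$ *two-sided NTA* if there are $M\ge2$ and $r_\Omega>0$, with $r_\Omega=\infty$ when $\Sigma$ is unbounded, such that the following hold for $x\in\Sigma$, $r<r_\Omega$ and both signs.

- **(N1)** $\Omega_\pm\cap B(x,r)$ contains a ball of radius $r/M$.
- **(N2)** Any $X,Y\in\Omega_\pm\cap B(x,r)$ are joined in $\Omega_\pm$ by a curve of length at most $M|X-Y|$. At each point $Z$ of the curve, $M\delta(Z)$ is at least the length of the shorter subarc from $Z$ to an endpoint.

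This is the usual reformulation of the corkscrew and Harnack chain conditions; see [AHMNT]. If also $\Sigma$ is $n$-Ahlfors regular, $\Omega$ is *two-sided chord-arc*. The domains in [MMM, Theorems 1.4–1.6] are of this kind, as recorded there. So are all bounded Lipschitz domains, all Lipschitz graph domains, and all images of a ball or half-space under bi-Lipschitz maps of $\mathbb R^d$.

Let $V\neq0$ be a finite-dimensional real Euclidean space with symmetric operators $e_1,\dots,e_d$ satisfying $e_ie_j+e_je_i=2\delta_{ij}$. An example is the complexified Clifford algebra, with $e_j$ acting as left multiplication by $i\mathbf e_j$. For $\xi\in\mathbb R^d$ and $v\in V$ write $\xi v=\sum\xi_je_jv$. Then $|\xi v|=|\xi||v|$, and $D=\sum e_j\partial_j$ satisfies $D^2=\Delta$. Put $T=\sum e_jR_j$.

**Theorem A.** *Let $\Omega\subset\mathbb R^d$ be two-sided chord-arc, with compact or unbounded boundary. Then (1.1) and (1.2) hold, with equivalence of norms. More strongly, $f\in L^1(\sigma;V)$ belongs to $H^1(\sigma;V)$ if and only if $Tf\in L^1(\sigma;V)$, and*
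$$\|f\|_{H^1(\sigma)}\approx\|f\|_{L^1(\sigma)}+\|Tf\|_{L^1(\sigma)}.$$

For a finite $V$-valued measure $h$, with total variation $\|h\|$, let $\mathcal Ch(X)=\int K(X-y)\,dh(y)$. Then $\mathcal Ch\in L^1_{\rm loc}$ and $D\mathcal Ch=h$. Let $\omega$ be the harmonic measure of $\Omega$, with poles as specified in Section 2.

**Theorem B.** *Let $\Omega$ be two-sided NTA. If $h$ is a finite $V$-valued measure on $\Sigma$ and $\mathcal Ch=0$ in $\Omega_-$, then $h=f\omega$ with $f\in H^1(\omega;V)$ and $\|f\|_{H^1(\omega)}\le C\|h\|$.*

The boundary in Theorem B may be fractal. The next theorem shows that harmonic measure cannot be avoided. In it, $\omega^X$ is the harmonic measure of $\mathbb R^d\setminus\Sigma$, and
$$\Delta_X=\Sigma\cap B(X,2\delta(X)),\qquad f_X=\mathbf 1_{\Delta_X}/\sigma(\Delta_X).$$

**Theorem C.** *Let $\Sigma\subset\mathbb R^d$ be a compact UR set. If (1.1) holds, then*
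$$\omega^X=k^X\sigma\quad\text{and}\quad\|k^X-f_X\|_{H^1(\sigma)}\le C\qquad\text{whenever }0<\delta(X)\le\operatorname{diam}\Sigma.\tag{P}$$
*If $d=2$, then (P) is equivalent to (1.1). There are UR sets on which (1.1) fails.*

We do not decide whether (P) is sufficient when $d\ge3$.

### Idea of the proof

The $L^1$ norms of successive mollifications of $h$ increase to $\|h\|$. Hence, up to a summable error, $h$ points in a single direction $v$ at each location and scale. Where it does, the hypothesis forces $\mathcal Ch$ to be close to $(\nabla u)v$, with $u$ a scalar harmonic function vanishing on $\Sigma$. The boundary Harnack principle then shows that, at smaller scales, $h$ is much closer to a constant vector times $\omega$.

The use of transversality to a fixed direction goes back to Janson [Ja] and Uchiyama [Uc]. Telescoping $L^1$ norms appear in [Bo1, ASW, St]. The coefficients $\alpha$ below are modelled on those of Tolsa [To].

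## 2. Preliminaries

We write $\mu(x,r)=\mu(B(x,r))$. For a unit vector $v\in V$, $w^{\perp v}$ is the component of $w$ orthogonal to $v$. Let $\mathcal T(x,r)$ be the set of real $\frac1r$-Lipschitz functions on $\mathbb R^d$ that vanish outside $B(x,r)$. In Sections 2–5, constants depend only on $d$, $V$, $M$ and, in Section 5, the Ahlfors regularity constant. If $\Sigma$ is compact they may also depend on $\Omega$ and the poles.

For a doubling measure $\mu$ on $\Sigma$, let $\|b\|_*$ be the supremum of the mean oscillations of $b$ over balls. This is the BMO norm if $\Sigma$ is unbounded. If $\Sigma$ is compact we add the mean of $|b|$, and constants belong to $H^1$. We use $(H^1)^*=\mathrm{BMO}$ and the following form of $\mathrm{VMO}^*=H^1$ [CW, Theorem 4.1].

**(D)** If a finite measure $h$ satisfies $|\int b\,dh|\le L\|b\|_{\mathrm{BMO}(\mu)}$ for all $b\in C_c(\Sigma)$, then $h=f\mu$ with $\|f\|_{H^1(\mu)}\le CL$.

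### Harmonic measure

Let $\Omega$ be two-sided NTA. By (N1), $\Sigma$ has Lebesgue measure zero.

If $\Sigma$ is unbounded, let $G$ and $\omega$ be the Green function and harmonic measure with pole at infinity [KT, §3]. If $\Sigma$ is compact, (N1) and (N2) show that $\Omega$ has finitely many components, with disjoint closures. We fix one pole in each component, and let $G$ and $\omega$ be the sums of the Green functions and of the harmonic measures. In both cases, extend $G$ by zero.

There is $r_*>0$, infinite in the unbounded case, such that $\Delta G=\omega$ in $\{\delta<10r_*\}$. For some $\gamma\in(0,1)$, and all $x\in\Sigma$ and $r<10r_*$, conditions (N1), (N2) and the following hold.

**(H1)** $\omega$ is doubling on $\Sigma$, and
$$\sup_{B(x,r)}G\approx r^{2-d}\omega(x,r),\qquad\int_{B(x,r)}|\nabla G|\approx r\,\omega(x,r).$$

**(H2)** Let $u$ be continuous on $\overline{B(x,r)}$, harmonic in $\Omega\cap B(x,r)$, and zero off $\Omega$. Then there is $\lambda\in\mathbb R$ such that, for $0<\rho<1$,
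$$\sup_{B(x,\rho r)}|u-\lambda G|\le C\rho^\gamma\,\frac{\sup_{B(x,\rho r)}G}{\sup_{B(x,r)}G}\,\sup_{B(x,r)}|u|.$$

**(H3)** Let $O=\Omega\cap B(x,r)$ and $q\in L^\infty(O)$, and let $w\in W^{1,2}_0(O)$ solve $\Delta w=q$. Then the zero extension of $w$ is continuous, and $\int|\nabla w|\le Cr^{1-\gamma}\int_O|q|\,\delta^\gamma$.

Doubling and the first estimate in (H1) are in [JK1, §4] and [KT, §3]. The second estimate follows from Caccioppoli's inequality and from testing $\Delta G=\omega$ against a bump function.

Property (H2) is the Hölder continuity of quotients of positive harmonic functions [JK1, Theorem 7.9]. One applies it to the solutions in $\Omega\cap B(x,r)$ with boundary data $u^+$ and $u^-$.

For (H3), the complement of $O$ has uniformly positive density at each boundary point. De Giorgi's boundary estimate [LU, Ch. 3, §14] gives the continuity of $w$. It also shows that if $|W|\le1$ and $z\in W_0^{1,2}(O)$ solves $\Delta z=\operatorname{div}W$, then $|z|\le Cr^{1-\gamma}\delta^\gamma$. Now use $\int\nabla w\cdot W=\int\nabla w\cdot\nabla z=-\int qz$.

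### A mollifier

Let $\psi$ be a smooth radial probability density, positive exactly on $B(0,\frac12)$, and write $\psi_s=s^{-d}\psi(\cdot/s)$. The infinite convolution $\varphi=\psi_1*\psi_{1/2}*\psi_{1/4}*\cdots$ is a smooth radial probability density supported in $\overline{B(0,1)}$. It satisfies
$$\varphi_s=\psi_s*\varphi_{s/2}.\tag{2.1}$$

## 3. A local decay estimate

For real $u$ we have $D((\nabla u)v)=(\Delta u)v$. The first lemma is an approximate converse.

**Lemma 3.1.** *Given a ball $B$ and $c_0,L,\varepsilon>0$, there is $\eta>0$ with the following property. Suppose that $\Phi:\overline B\to V$ satisfies $\|\Phi\|_{C^2(\overline B)}\le L$ and vanishes on a ball $B'\subset B$ of radius $c_0$. Suppose that $|v|=1$ and $\int_B|(D\Phi)^{\perp v}|\le\eta$. Then some real $u\in C^2(B)$ satisfies $\|\Phi-(\nabla u)v\|_{C^1(\frac12B)}\le\varepsilon$.*

*Proof.* Otherwise take counterexamples $\Phi_i,v_i,B_i'$ with $\eta_i\to0$. Along a subsequence, $v_i\to v$, $B_i'\to B'$ and $\Phi_i\to\Phi$ in $C^1(\overline B)$. Then $\Phi=0$ on $B'$, and $D\Phi=qv$ with $q$ real and Lipschitz.

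Let $u_1=E*(q\mathbf 1_B)\in C^2(B)$. The function $\Phi-(\nabla u_1)v$ is annihilated by $D$, so it is real analytic in $B$. On $B'$ it takes values in the subspace $\{\xi v:\xi\in\mathbb R^d\}$. Hence it equals $Wv$ throughout $B$, for an analytic vector field $W$.

On $B'$ we have $W=-\nabla u_1$. By analyticity $W$ is curl free in $B$, so $W=\nabla u_2$. Thus $\Phi=(\nabla u)v$ with $u=u_1+u_2$. This $u$ works for $\Phi_i,v_i$ when $i$ is large, a contradiction. ∎

**Lemma 3.2.** *There are $t_0>0$ and a power of two $A$ such that the following holds for $0<\rho,t\le t_0$. Let $B=B(x,r)$ with $x\in\Sigma$ and $r<r_*$. Let $U\in L^1(B;V)$ vanish in $\Omega_-\cap B$ and satisfy $DU=0$ in $\Omega\cap B$. For a unit vector $v$ put*
$$\mathcal E=t^{\gamma-1}\int_{B\cap\{\delta<Atr\}}|U|+t^\gamma\int_B|U|+C_t\,r\int_{\frac12B}\big|(\varphi_{tr}*DU)^{\perp v}\big|,$$
*with $C_t$ sufficiently large. Then*
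$$\frac{\omega(x,r)}{\rho\,\omega(x,\rho r)}\,\inf_{\lambda\in\mathbb R}\int_{\rho B}|U-\lambda(\nabla G)v|\le C\rho^\gamma\int_B|U|+C_\rho\,\mathcal E.\tag{3.1}$$
*Here $C$ is independent of $\rho$ and $t$, and $C_\rho$ is independent of $t$.*

*Proof.* Rescale so that $x=0$ and $r=1$, and write $B_s=B(0,s)$. Fix $s=1/(100M)$ and a power of two $A\ge11M^2$. Take $t_0$ small in terms of $M$. Put $I=\int_{B_1\cap\{\delta<At\}}|U|$.

*Step 1: a scalar potential.* Let $\Phi=\varphi_t*U$ on $\overline{B_{1/2}}$. By the mean value property, $\Phi=U$ where $\delta>t$. By (N1), $\Phi$ vanishes on a ball of radius $1/(4M)$. Also $\|\Phi\|_{C^2}\le C_t\int_{B_1}|U|$. Lemma 3.1 with $\varepsilon=t^3$, and homogeneity, give a real $u$ with
$$\|\Phi-(\nabla u)v\|_{C^1(B_{1/4})}\le\theta:=t^3\int_{B_1}|U|+C_t'\int_{B_{1/2}}|(D\Phi)^{\perp v}|.$$
(If the last integral exceeds $\eta\int_{B_1}|U|$, take $u=0$.) In $B_{1/4}$ we therefore have:

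- $|\nabla u|\le|\Phi|+\theta$ everywhere;
- $|\Delta u|\le C\theta$ on $\{\delta>t\}$;
- $|\nabla u|\le\theta$ on $\Omega_-\cap\{\delta>t\}$.

*Step 2: $u$ is small near $\Sigma$.* Let $S=\Omega_-\cap B_{2s}\cap\{\delta>2Mt\}$. By (N2), any two points of $S$ are joined by a curve of length at most $1$ in $\Omega_-\cap B_{1/4}\cap\{\delta>t\}$. After subtracting a constant from $u$, we have $|u|\le\theta$ on $S$.

Cover $\Lambda=B_s\cap\{\delta<4t\}$ by boundedly overlapping balls $B^i=B(y_i,10M^2t)\subset B_{2s}$ with $y_i\in\Sigma$. By (N1), each $B^i$ contains a ball of radius $5Mt$ lying in $S$. Poincaré's inequality gives
$$\int_{B^i}|u|\lesssim t\int_{B^i}|\nabla u|+\theta|B^i|.$$
Since $\sum_i\int_{B^i}|\Phi|\lesssim I$, summation yields
$$\int_\Lambda\big(t^{-1}|u|+|\nabla u|\big)\lesssim I+\theta/t.\tag{3.2}$$

*Step 3: harmonic replacement.* Take a smooth $\zeta$ that equals $1$ on $\Omega\cap\{\delta\ge4t\}$, vanishes off $\Omega\cap\{\delta>2t\}$, and satisfies $|\nabla^j\zeta|\lesssim t^{-j}$ for $j\le2$. By (3.2), the bounded function $q=\Delta(\zeta u)$ satisfies
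$$\int_{B_s}|q|\,\delta^\gamma\lesssim\theta+t^{\gamma-1}(I+\theta/t)\lesssim\mathcal E.$$
Let $w$ be given by (H3) in $\Omega\cap B_s$, and put $u_0=\zeta u-w$. Then $u_0\in W^{1,2}(B_s)$ is continuous, harmonic in $\Omega\cap B_s$, and zero off $\Omega$. Use Step 1 off $\Lambda$, (3.2) on $\Lambda$, and (H3) for $w$. This gives
$$\int_{B_s}|U-(\nabla u_0)v|\lesssim\mathcal E.\tag{3.3}$$

*Step 4: boundary Harnack.* The function $|u_0|$ is subharmonic in $B_s$ and vanishes on a ball of radius $s/M$. Hence
$$\sup_{B_{s/2}}|u_0|\lesssim\int_{B_s}|u_0|\lesssim\int_{B_s}|\nabla u_0|\lesssim\int_{B_1}|U|+\mathcal E.$$
Take $\lambda$ from (H2) on $B_{s/2}$. Apply Caccioppoli's inequality to the subharmonic function $|u_0-\lambda G|$ and use (H1):
$$\int_{B_\rho}|\nabla(u_0-\lambda G)|\lesssim\rho^{d-1}\sup_{B_{2\rho}}|u_0-\lambda G|\lesssim\rho^{1+\gamma}\frac{\omega(B_\rho)}{\omega(B_1)}\Big(\int_{B_1}|U|+\mathcal E\Big).$$
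Together with (3.3) and doubling, this proves (3.1). ∎

## 4. Proof of Theorem B

Let $F=\mathcal Ch$. For $x\in\Sigma$, $r<r_*$ and a $V$-valued measure $\mu$, define
$$\beta(x,r)=\frac1{r\,\omega(x,r)}\min_{c\in V}\int_{B(x,r)}|F-(\nabla G)c|,$$
$$\alpha_\mu(x,r)=\frac1{\omega(x,r)}\min_{c\in V}\sup_{\phi\in\mathcal T(x,r)}\Big|\int\phi\,d(\mu-c\,\omega)\Big|,$$
$$m(x,r)=\frac1{\omega(x,r)}\sup_{\phi\in\mathcal T(x,r)}\Big|\int\phi\,dh\Big|,$$
$$\kappa_t(x,r)=\frac1{\omega(x,r)}\min_{|v|=1}\int_{B(x,r/2)}|(\varphi_{tr}*h)^{\perp v}|.$$
These are Borel functions of $x$. Since $D(F-(\nabla G)c)=h-c\,\omega$ in $\{\delta<10r_*\}$, integration by parts gives
$$\alpha_h\le\beta.\tag{4.1}$$
Write $\mathcal A_rg(x)=\omega(x,r)^{-1}\int_{B(x,r)}g\,d\omega$. We will use the following obvious fact:
$$\int_S\frac{d\omega(x)}{\omega(x,r)}\le1\qquad\text{if }\operatorname{diam}S<r.\tag{4.2}$$

### 4.1. Estimates for $\beta$

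**Lemma 4.1.** *For each $r<r_*$, $\int\beta(x,r)\,d\omega(x)\le C\|h\|$.*

*Proof.* Let $Y$ be the centre of a ball in $\Omega_-\cap B(x,r)$ given by (N1). Since $F$ vanishes near $Y$,
$$F(X)=\int\big[K(X-y)-K(Y-y)-(X-Y)\cdot\nabla K(Y-y)\big]\,dh(y).$$
The integral of the modulus of the bracket over $X\in B(x,r)$ is at most $Cr(1+|x-y|/r)^{-d-1}$. For $|x-y|\le4r$ this follows by estimating the three terms separately, using $|Y-y|\ge r/M$. For $|x-y|>4r$ it follows from Taylor's formula.

Taking $c=0$ gives
$$\beta(x,r)\lesssim\omega(x,r)^{-1}\int(1+|x-y|/r)^{-d-1}\,d|h|(y).$$
Integrate in $x$, applying (4.2) on a grid of cubes of diameter $r/2$. ∎

**Lemma 4.2.** *Let $\rho$ and $t=2^{-J}$ be sufficiently small, with $J\in\mathbb N$. Then*
$$\beta(x,\rho r)\le(C\rho^\gamma+C_\rho t^\gamma)\beta(x,r)+C_\rho t^\gamma\sum_{j=1}^J\mathcal A_r\big[\beta(\cdot,2^{-j}r)\big](x)+C_{\rho,t}\,\kappa_t(x,r).$$

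*Proof.* Let $c(y,s)$ be a minimizer for $\beta(y,s)$. Since $|(\nabla G)c|=|\nabla G||c|$, (H1) gives
$$|c(y,s/2)-c(z,s)|\lesssim\beta(z,s)\qquad\text{if }B(y,s/2)\subset B(z,s).\tag{4.3}$$
Put $c=c(x,r)$, let $v$ be a minimizer for $\kappa_t(x,r)$, and set $\tau=\beta(x,r)+\kappa_t(x,r)$.

Take a $\frac4r$-Lipschitz function $\phi$ with $\mathbf 1_{B(x,r/4)}\le\phi\le\mathbf 1_{B(x,r/2)}$. Then $\tilde\phi=\varphi_{tr}*\phi$ lies in $4\mathcal T(x,r)$ and equals $1$ on $B(x,r/8)$. By (4.1),
$$|c^{\perp v}|\int\tilde\phi\,d\omega\le\Big|\int\tilde\phi\,d(h-c\,\omega)\Big|+\int\phi\,|(\varphi_{tr}*h)^{\perp v}|\lesssim\tau\,\omega(x,r).$$
So $c'=\langle c,v\rangle v$ satisfies $|c-c'|\lesssim\tau$. Put $U=F-(\nabla G)c'$. Then
$$\int_{B(x,r)}|U|\lesssim r\,\omega(x,r)\,\tau,\qquad(DU)^{\perp v}=h^{\perp v}\ \text{ in }B(x,r).\tag{4.4}$$

Let $s=2Atr$, a dyadic fraction of $r$. For $y\in\Sigma\cap B(x,r/2)$, iterating (4.3) and using (H1) gives
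$$\frac1{s\,\omega(y,s)}\int_{B(y,s)}|U|\lesssim\tau+\sum_{j=1}^J\beta(y,2^{-j}r).$$
If $X\in B(x,r/4)$ and $\delta(X)<s/2$, then $B(X,s)\subset B(x,r/2)$. By doubling, we also have $\int_{B(X,s)}\omega(y,s)^{-1}d\omega(y)\gtrsim1$. Integrating the last display in $y$ therefore yields
$$\int_{B(x,r/4)\cap\{\delta<Atr\}}|U|\lesssim t\,r\,\omega(x,r)\Big(\tau+\sum_{j=1}^J\mathcal A_r\big[\beta(\cdot,2^{-j}r)\big](x)\Big).\tag{4.5}$$
Apply Lemma 3.2 to $U$ on $B(x,r/4)$ with parameters $4\rho$ and $4t$, and insert (4.4) and (4.5). ∎

### 4.2. Carleson sequences

Fix $r_0<r_*$ and an integer $N\ge1$. No constant below depends on them. Put $r_k=2^{-k}r_0$, $\beta_k=\beta(\cdot,r_k)$ and $m_k=m(\cdot,r_k)$.

Call a sequence $a=(a_k)_{k\ge0}$ of Borel functions on $\Sigma$ *admissible* if $0\le a_k\le1$ and
$$\int_{B(z,r)}\sum_{k:\,r_k\le r}a_k^2\,d\omega\le\omega(z,r)\qquad(z\in\Sigma,\ r>0).$$
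Taking suprema over admissible sequences, define
$$\mathcal N=\sup_a\sum_{k=0}^N\int\beta_ka_k\,d\omega,\qquad\mathcal L=\sup_a\sum_{k=0}^N\int m_ka_k^2\,d\omega.$$
By Lemma 4.1, $\mathcal N<\infty$. Our goal is the bound $\mathcal N\lesssim\|h\|$.

Let $\{x_i^k\}_i$ be a maximal $r_k/20$-separated subset of $\Sigma$. Put $B_i^k=B(x_i^k,r_k/10)$ and $Q_i^k=B(x_i^k,2r_k)$. For each $k$ these balls have bounded overlap. Choose nonnegative $C/r_k$-Lipschitz functions $\phi_i^k$, supported in $B_i^k$, with $\sum_i\phi_i^k=1$ on $\Sigma$ and $\int\phi_i^k\,d\omega\approx\omega(Q_i^k)$. For bounded $b:\Sigma\to V$ set
$$b_i^k=\frac{\int\phi_i^k\,b\,d\omega}{\int\phi_i^k\,d\omega},\qquad h_i^k=\frac{\int\phi_i^k\,dh}{\int\phi_i^k\,d\omega},\qquad P_kb=\sum_ib_i^k\phi_i^k.$$
In this section $\|\cdot\|_*$ refers to $\omega$.

**Lemma 4.3.** *For bounded $b$, $\ \big|\int\langle P_Nb-P_0b,dh\rangle\big|\le C\|b\|_*\,\mathcal N$.*

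*Proof.* The definitions give
$$\int\langle b-P_kb,dh\rangle=\sum_i\int\phi_i^k\,\langle b-b_i^k,\ dh-h_i^k\,d\omega\rangle.$$
Subtract the same identity at level $k+1$, and write $\phi_{ij}=\phi_i^k\phi_j^{k+1}$. Then $\int\langle P_{k+1}b-P_kb,dh\rangle$ equals
$$\sum_{i,j}\Big[\Big\langle b_j^{k+1}-b_i^k,\int\phi_{ij}\,d(h-h_i^k\omega)\Big\rangle+\Big\langle\int\phi_{ij}(b-b_j^{k+1})\,d\omega,\ h_j^{k+1}-h_i^k\Big\rangle\Big].$$

Suppose that $\phi_{ij}\not\equiv0$ and $x\in\Sigma\cap B_i^k$. Then $\phi_i^k$, $\phi_j^{k+1}$ and $\phi_{ij}$ lie in $C\mathcal T(x,r_k)$. So $h_i^k$ and $h_j^{k+1}$ are within $C\alpha_h(x,r_k)$ of a minimizer for $\alpha_h(x,r_k)$. The same holds for $b\omega$ in place of $h$. Hence the $(i,j)$ term has modulus at most $C\alpha_{b\omega}(x,r_k)\alpha_h(x,r_k)\,\omega(B_i^k)$. Averaging in $x$ and using (4.1),
$$\Big|\int\langle P_{k+1}b-P_kb,dh\rangle\Big|\lesssim\int\alpha_{b\omega}(\cdot,r_k)\,\beta_k\,d\omega.$$

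It remains to show that $(\alpha_{b\omega}(\cdot,r_k))_k$ is $C\|b\|_*$ times an admissible sequence. Clearly $\alpha_{b\omega}\le\|b\|_*$.

For $Q=Q_i^k$, take $c=b_i^k$ in the definition of $\alpha_{b\omega}$. This amounts to subtracting from each test function the multiple of $\phi_i^k$ that has the same integral. So there is $\chi_Q\in\mathcal T(x_i^k,2r_k)$ with $\int\chi_Q\,d\omega=0$ and
$$\alpha_{b\omega}(x,r_k)\lesssim\omega(Q)^{-1}\Big|\int\chi_Q\,b\,d\omega\Big|\qquad(x\in\Sigma\cap B_i^k).$$

If $Q'$ lies $j\ge0$ generations below $Q$, then $|\int\chi_Q\chi_{Q'}d\omega|\le2^{-j}\omega(Q')$. The integral vanishes unless the two balls meet. By bounded overlap and doubling, $\sum_{Q'}|\int\chi_Q\chi_{Q'}d\omega|\lesssim\omega(Q)$, the sum running over all generations. Hence $\|\sum\lambda_Q\chi_Q\|_{L^2(\omega)}^2\lesssim\sum\lambda_Q^2\,\omega(Q)$, and by duality
$$\sum_Q\omega(Q)^{-1}\Big|\int\chi_Q\,g\,d\omega\Big|^2\lesssim\|g\|_{L^2(\omega)}^2.$$
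Given $B(z,r)$, apply this to $g=(b-\bar b)\mathbf 1_{B(z,4r)}$, where $\bar b$ is the mean of $b$ on $B(z,4r)$. The John–Nirenberg inequality then gives the required Carleson condition. ∎

**Lemma 4.4.** $\mathcal L\le C(\mathcal N+\|h\|)$.

*Proof.* Let $a$ be admissible. For $Q=Q_i^k$ with $k\le N$, put $\lambda_Q=\omega(Q)^{-1}\int_{B_i^k}a_k^2\,d\omega\le1$. Choose $\phi_Q\in\mathcal T(x_i^k,2r_k)$ and a unit vector $v_Q$ such that
$$m_k\lesssim\omega(Q)^{-1}\Big\langle v_Q,\int\phi_Q\,dh\Big\rangle\quad\text{on }\Sigma\cap B_i^k.$$
The bounded function $b=\sum_Q\lambda_Q\phi_Qv_Q$ then satisfies $\sum_{k\le N}\int m_ka_k^2\,d\omega\lesssim\int\langle b,dh\rangle$.

Fix a ball $B(z,r)$. By admissibility, the terms of $b$ with $r_k\le r$ whose balls meet $B(z,r)$ have total $L^1(\omega)$ norm at most $C\omega(z,r)$. The terms with $r_k>r$ add up to a $C/r$-Lipschitz function. Thus $\|b\|_*\lesssim1$.

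The case $r=r_0$ also gives $|P_0b|\lesssim1$. Since $b$ is $C/r_N$-Lipschitz, $|b-P_Nb|\lesssim1$ on $\Sigma$. Now apply Lemma 4.3. ∎

### 4.3. The changes of direction are summable

**Lemma 4.5.** *For $t=2^{-J}\le\frac12$ and admissible $a$,*
$$\sum_{k=0}^N\int\kappa_t(\cdot,r_k)\,a_k\,d\omega\le C_t\,\|h\|^{1/2}\mathcal L^{1/2}.$$

*Proof.* Fix $r=r_k$, put $H=\varphi_{tr}*h$, and define
$$p_k(x)=\frac1{\omega(x,r)}\min_{|v|=1}\int_{B(x,r/2)}\big(|H|-\langle H,v\rangle\big).$$
For $Y\in B(x,r/2)$ we have $\varphi_{tr}(Y-\cdot)\in C_tr^{-d}\mathcal T(x,r)$. Hence $\int_{B(x,r/2)}|H|\le C_t\,m_k(x)\,\omega(x,r)$. Since $|H^{\perp v}|^2\le2|H|(|H|-\langle H,v\rangle)$, Cauchy–Schwarz gives
$$\kappa_t(x,r_k)^2\le C_t\,m_k(x)\,p_k(x).\tag{4.6}$$

By (2.1), $\varphi_{4r}*h=\Psi*H$, where $\Psi=\psi_{4r}*\psi_{2r}*\dots*\psi_{2tr}$. This probability density satisfies $\Psi\ge c_tr^{-d}$ on $B(0,r)$.

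For $Z\in B(x,r/2)$, choose a unit vector $v$ with $\langle\Psi*H(Z),v\rangle=|\Psi*H(Z)|$. Then
$$(\Psi*|H|)(Z)-|\Psi*H(Z)|=\int\Psi(Z-Y)\big(|H|-\langle H,v\rangle\big)(Y)\,dY\ge c_tr^{-d}\,\omega(x,r)\,p_k(x).$$
The left side is nonnegative on all of $\mathbb R^d$. Integrate over $Z\in B(x,r/2)$, and then in $x$ against $d\omega(x)/\omega(x,r)$. By (4.2),
$$\int p_k\,d\omega\le C_t\big(\|\varphi_{r_{k+J}}*h\|_{L^1(\mathbb R^d)}-\|\varphi_{r_{k-2}}*h\|_{L^1(\mathbb R^d)}\big).$$
The sum over $k$ telescopes and is at most $C_t(J+2)\|h\|$. The lemma follows from (4.6) and Cauchy–Schwarz. ∎

### 4.4. Conclusion

Admissibility is stable under two operations.

First, if $a$ is admissible, so is $(a_{k+\ell})_{k\ge0}$ for each $\ell\ge0$.

Second, for $j\ge1$ let $a'_{k+j}=\mathcal A_{r_k}a_k$, with $a'_k=0$ for $k<j$. Then $a'/(C\sqrt j)$ is admissible. Indeed, when $r_k\le r$, Jensen's inequality and doubling give
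$$\int_{B(z,r)}(\mathcal A_{r_k}a_k)^2\,d\omega\lesssim\int_{B(z,2r)}a_k^2\,d\omega.$$
At most $j$ other indices $k$ satisfy $r_{k+j}\le r$, and for these we use $\mathcal A_{r_k}a_k\le1$.

By doubling, $\int g_1\,\mathcal A_rg_2\,d\omega\approx\int g_2\,\mathcal A_rg_1\,d\omega$ for nonnegative $g_1,g_2$. Using Lemma 4.1 for the indices exceeding $N$, we get
$$\sum_{k=0}^N\int a_k\,\mathcal A_{r_k}\beta_{k+j}\,d\omega\le C\sqrt j\,\mathcal N+Cj\|h\|.\tag{4.7}$$

Take $\rho=2^{-\ell}$ and $t=2^{-J}$. In the sum defining $\mathcal N$, estimate the first $\ell$ terms by Lemma 4.1. Estimate the remaining terms $\int\beta_{k+\ell}\,a_{k+\ell}\,d\omega$ by Lemma 4.2. By (4.7) and Lemmas 4.4 and 4.5,
$$\mathcal N\le\big(C2^{-\gamma\ell}+C_\ell2^{-\gamma J}J^{3/2}\big)\mathcal N+C_{\ell,J}\|h\|+C_{\ell,J}\|h\|^{1/2}(\mathcal N+\|h\|)^{1/2}.$$
Choose $\ell$, and then $J$, so that the first coefficient is at most $\frac12$. Since $\mathcal N$ is finite, it follows that $\mathcal N\le C\|h\|$.

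Let $b\in C_c(\Sigma;V)$. Then $P_Nb\to b$ uniformly as $N\to\infty$, so Lemma 4.3 gives
$$\Big|\int\langle b,dh\rangle\Big|\le\big(C\|b\|_*+\|P_0b\|_\infty\big)\|h\|.$$
If $\Sigma$ is compact, take $r_0=r_*/2$. Then $\|P_0b\|_\infty\lesssim\|b\|_{L^1(\omega)}$. If $\Sigma$ is unbounded, doubling gives $\omega(\Sigma)=\infty$, so $\|P_0b\|_\infty\to0$ as $r_0\to\infty$. In both cases
$$\Big|\int\langle b,dh\rangle\Big|\le C\|b\|_{\mathrm{BMO}(\omega)}\|h\|.\tag{4.8}$$
Theorem B now follows from (D). ∎

## 5. Proof of Theorem A

Let $\nu$ be the outward normal of $\Omega_+$. We use three known facts.

1. $\Sigma$ is UR, and the harmonic measures $\omega_\pm$ of $\Omega_\pm$ belong to $A_\infty(\sigma)$ [DJ, Se]. By the reverse Hölder and John–Nirenberg inequalities, $\|b\|_{\mathrm{BMO}(\omega_\pm)}\lesssim\|b\|_{\mathrm{BMO}(\sigma)}$.
2. For $f\in L^2(\sigma;V)$, the function $F=\mathcal C(f\sigma)$ has its nontangential maximal function in $L^2(\sigma)$. Its nontangential limits from $\Omega_\pm$ are $F_\pm=\mp\frac12\nu f+Tf$ a.e. See [HMT, §3] and [GHA, Vol. III].
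3. Let $W$ be a smooth divergence-free field in $\Omega_\pm$ with nontangential limits a.e. and an integrable nontangential maximal function. If $\Omega_\pm$ is the complement of a compact set, assume also that $W(y)=o(|y|^{1-d})$ at infinity. Then $\int\nu\cdot W\,d\sigma=0$ [GHA, Vol. I, Ch. 1].

Let $f$ and $Tf$ belong to $L^1(\sigma;V)$. Put $h_\pm=\frac12f\mp\nu\,Tf$, so that $f=h_++h_-$. We claim that
$$\mathcal C(h_\pm\sigma)=0\quad\text{in }\Omega_\mp.\tag{5.1}$$

First we check (5.1) for every $f\in L^2$. In that case $h_\pm=\mp\nu F_\pm$. Fix $X\in\Omega_\mp$ and put $W_j(y)=K(X-y)e_jF(y)$ in $\Omega_\pm$. Then
$$\sum_j\partial_jW_j=-(\Delta E)(X-y)F(y)+K(X-y)DF(y)=0.$$
Both $K(X-\cdot)$ and $F$ have nontangential maximal functions in $L^2$. When $\Sigma$ is compact, $W=O(|y|^{2-2d})$ at infinity. Fact 3 gives (5.1).

To pass to $L^1$, it suffices to find $f_\lambda\in L^2$ with $f_\lambda\to f$ and $Tf_\lambda\to Tf$ in $L^1$. We use a device of Bourgain [Bo3].

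Take the dyadic Calderón–Zygmund decomposition $f=f_\lambda+\sum_Qb_Q$ at a large height $\lambda$. Let $\varepsilon_\lambda$ be the integral of $|f|$ over the union of the stopping cubes, so $\varepsilon_\lambda\to0$ as $\lambda\to\infty$. Let $O_\lambda$ be the union of fixed large dilates of these cubes. Then
$$\sum_Q\|b_Q\|_1\le2\varepsilon_\lambda,\qquad\sigma(O_\lambda)\lesssim\varepsilon_\lambda/\lambda,\qquad\|f_\lambda\|_2^2\lesssim\lambda\|f\|_1.$$
Off $O_\lambda$ use the cancellation of the $b_Q$. On $O_\lambda$ use the $L^2$ bound for $Tf_\lambda$. This gives
$$\|Tf-Tf_\lambda\|_1\lesssim\varepsilon_\lambda+\int_{O_\lambda}|Tf|\,d\sigma+(\varepsilon_\lambda\|f\|_1)^{1/2}\longrightarrow0,$$
and (5.1) is proved.

Apply (4.8) to $h_\pm\sigma$ in $\Omega_\pm$, and use Fact 1. For $b\in C_c(\Sigma;V)$ we obtain
$$\Big|\int\langle b,f\rangle\,d\sigma\Big|\lesssim\|b\|_{\mathrm{BMO}(\sigma)}\big(\|f\|_1+\|Tf\|_1\big).$$
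By (D), $\|f\|_{H^1}\lesssim\|f\|_1+\|Tf\|_1$. The reverse inequality is the standard $H^1\to L^1$ bound for Calderón–Zygmund operators. Applying the result to $fv$, with $f$ scalar and $v$ a fixed unit vector, proves (1.1).

Finally, let $b\in\mathrm{BMO}(\sigma)$. By (1.1), the map $f\mapsto(f,R_1f,\dots,R_df)$ embeds $H^1$ isomorphically in $(L^1)^{d+1}$. The Hahn–Banach theorem gives $g_0,\dots,g_d$ with $\|g_j\|_\infty\lesssim\|b\|_{\mathrm{BMO}}$ such that, for every atom $f$,
$$\int bf\,d\sigma=\int g_0f\,d\sigma-\sum_j\int g_jR_jf\,d\sigma=\int\Big(g_0+\sum_jR_jg_j\Big)f\,d\sigma.$$
Thus $b=g_0+\sum R_jg_j$, up to a constant when $\Sigma$ is unbounded. Since each $R_j$ maps $L^\infty$ boundedly into BMO, (1.2) follows. ∎

## 6. Proof of Theorem C

Here constants may depend on $\Sigma$. Write $R=(R_1,\dots,R_d)$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator of $\sigma$, and let $b_{\Delta_X}$ be the $\sigma$-mean of $b$ on $\Delta_X$.

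We use two standard estimates for Ahlfors regular sets. The first is Bourgain's bound $\omega^X(\Delta_X)\ge c$; see [Bo2] and [HL, §2]. The second follows from Bourgain's estimate by the maximum principle. If $G^X$ is the Green function with pole $X$, extended by zero, then
$$\sup_{B(x,t)}G^X\le Ct^{2-d}\,\omega^X(x,Ct)\qquad(x\in\Sigma,\ t\ll\delta(X)).\tag{6.1}$$

### Necessity

Assume (1.1). By the weak type $(1,1)$ bound, the right side of (1.1) is complete in the graph norm. The open mapping theorem gives $\|f\|_{H^1}\lesssim\|f\|_1+\|Rf\|_1$.

Fix $X$ and $t\ll\delta(X)$. Let $\{\phi_i\}$ be a partition of unity at scale $t$ as in §4.2, with $\int\phi_i\,d\sigma\approx t^n$. Put
$$g_t=\sum_i\frac{\int\phi_i\,d\omega^X}{\int\phi_i\,d\sigma}\,\phi_i,\qquad K^t=\varphi_t*K.$$
Then $\|g_t\|_1\le1$, and $g_t\sigma\to\omega^X$ weakly as $t\to0$. The kernel $K^t$ equals $K$ for $|x|>t$, and satisfies $|K^t|\lesssim t^{-n}$ and $|\nabla K^t(x)|\lesssim(t+|x|)^{-d}$.

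Each of the following four functions is bounded in $L^1(\sigma)$, uniformly in $X$ and $t$.

- $Rg_t-K^t*(g_t\sigma)$. Indeed, $R\phi_i-K^t*(\phi_i\sigma)$ is supported in a ball of radius $Ct$, so it has $L^1$ norm at most $Ct^n$ by the $L^2$ bound.
- $K^t*(g_t\sigma-\omega^X)$. The measure here is a sum of mean-zero pieces supported in balls of radius $t$, whose total variations add up to at most $2$. Use the bound on $\nabla K^t$.
- $K^t*\omega^X-K(\cdot-X)$. Since $\nabla G^X=K*\omega^X-K(\cdot-X)$, this function equals $\nabla\varphi_t*G^X$ on $\Sigma$. By (6.1) its modulus at $x$ is at most $Ct^{-n}\omega^X(x,Ct)$.
- $K(\cdot-X)-Rf_X$. Use the $L^2$ bound on $B(X,4\delta(X))$ and the smoothness of $K$ elsewhere.

Adding these gives $\|R(g_t-f_X)\|_1\le C$. Hence $\|g_t-f_X\|_{H^1}\le C$. Letting $t\to0$ and using (D) proves (P).

### Failure on a UR set

Bishop and Jones [BJ] constructed a planar UR set whose harmonic measure is not absolutely continuous with respect to $\sigma$; see also [HL, §1]. By the maximum principle, this property persists on a compact Ahlfors regular subset containing a bounded null set of positive harmonic measure. Such a subset is UR. On it (P) fails, and therefore so does (1.1).

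### Sufficiency in the plane

Let $d=2$ and assume (P). By truncation and monotone convergence, every nonnegative $b\in\mathrm{BMO}$ satisfies
$$\Big|\int b\,d\omega^X-b_{\Delta_X}\Big|\le C\|b\|_{\mathrm{BMO}}\qquad(0<\delta(X)\le\operatorname{diam}\Sigma).\tag{6.2}$$

Let $f$ be real, with $g=|f|+|Rf|\in L^1$. Put $F=K*(f\sigma)$. This field is antiholomorphic off $\Sigma$, so $\log|F|$ is subharmonic there. Let
$$b=\log\big(1+(\mathcal M\sqrt g\,)^2\big),\qquad u(X)=\int b\,d\omega^X.$$
Then $b\in\mathrm{BMO}$ by the Coifman–Rochberg theorem [CR], and $g\le e^b\in L^1$.

For $x\in\Delta_Z$, the value $F(Z)$ differs from the integral defining $Rf(x)$, truncated at $\delta(Z)$, by at most
$$C\int\frac{\delta(Z)}{(\delta(Z)+|x-y|)^2}\,|f(y)|\,d\sigma(y).$$
Consequently $F^*(x)=\sup\{|F(Z)|:x\in\Delta_Z\}$ belongs to weak $L^1$. Moreover, for a.e. $x$, as $Z\to x$ with $x\in\Delta_Z$,
$$\limsup|F(Z)|\le Cg(x),\qquad\liminf u(Z)\ge b(x)-C.$$
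The second bound comes from (6.2).

For a large constant $C_0$, put
$$w=(\log|F|-u-C_0)^+,\qquad w_t^*(x)=\sup\{w(Z):x\in\Delta_Z,\ \delta(Z)\le t\}.$$
Then $w_t^*\to0$ a.e. as $t\to0$. Also $w_t^*\le2\log^+\mathcal M\sqrt{F^*}$. This majorant is in BMO, so by (6.2) it is $\omega^X$-integrable.

When $\delta(Z)=t$, we have $w(Z)\le\inf_{\Delta_Z}w_t^*$. Bourgain's bound gives $w(Z)\le C\int w_t^*\,d\omega^Z$ at these points. Since $w$ is subharmonic and vanishes near infinity, the inequality extends to $\{\delta>t\}$. Dominated convergence now gives $w=0$.

Put $W=e^{2b/3}\in L^{3/2}$. By (6.2) and Jensen's inequality,
$$|F(X)|\lesssim\exp(b_{\Delta_X})\le(W_{\Delta_X})^{3/2}\qquad(0<\delta(X)\le\operatorname{diam}\Sigma).$$
Let $x\in\Sigma$, $r\le\operatorname{diam}\Sigma$ and $\phi\in\mathcal T(x,r)$. For $X\in B(x,r)$ we have $W_{\Delta_X}\lesssim(r/\delta(X))\,\mathcal MW(x)$. Since $\operatorname{div}F=f\sigma$, Fubini's theorem gives
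$$\frac1r\Big|\int\phi f\,d\sigma\Big|\le\frac1{r^2}\int_{B(x,r)}|F|\lesssim\frac{\mathcal MW(x)^{1/2}}{r^2}\int_{B(x,3r)}W(y)\int_{B(y,2r)}\frac{r^{1/2}\,dX}{|X-y|^{3/2}}\,d\sigma(y)\lesssim\mathcal MW(x)^{3/2}.$$
Larger radii contribute at most $C\|f\|_1$. Thus the grand maximal function of $f$ is integrable. By the maximal characterization of Macías and Segovia [MS], $f\in H^1(\sigma)$. This proves (1.1). ∎
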